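\documentclass[a4paper,10pt,parskip=half]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\ub}{\bar u}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\setkomafont{title}{\normalfont\Large}
\title{Shrinking to a point: the structure of mass aggregation in supercritical Keller--Segel systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\KOMAoptions{abstract=true}
\begin{abstract}
\noindent
We study radially symmetric blow-up in the Keller--Segel system
\[
  u_t=\nabla\cdot(u^{m-1}\nabla u-u\nabla v),\qquad 0=\Delta v-\mu+u
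\]
in balls of $\R^n$, $n\ge3$, for $1\le m<2-\frac2n$.
We prove that a Dirac mass at the blow-up time $T$ can arise in only one way.
It is carried to the origin by finitely many concentric shells, whose radii, heights and shapes are determined to leading order by their masses.
No assumption is made on the size or shape of the initial data.
\\[2pt]
For $m>1$, every finite list of shell masses occurs, and the entire support of the solution can shrink to a point.
For $m=1$ and $3\le n\le9$, every radial blow-up without a Dirac mass is of type~I.
In these dimensions the only radial blow-up rates are therefore $(T-t)^{-1}$ and $(T-t)^{-2+\frac2n}$.
\end{abstract}

\section{Introduction}
This paper is about how far chemotactic attraction can contract a population. We consider
\begin{equation}\label{ks}
\begin{cases}
u_t=\nabla\cdot(u^{m-1}\nabla u-u\nabla v)&\text{in }\Omega\times(0,T),\\
0=\Delta v-\mu+u,\quad \mu=\frac1{|\Omega|}\int_\Omega u_0,&\text{in }\Omega\times(0,T),\\
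\partial_\nu u=\partial_\nu v=0&\text{on }\partial\Omega\times(0,T),\\
u(\cdot,0)=u_0&\text{in }\Omega,
\end{cases}
\end{equation}
where $\Omega=B_R(0)\subset\R^n$, $u$ is a cell density and $v$ is a signal produced by the cells.
For $m=1$ this is the model of J\"ager and Luckhaus \cite{JL}.
For $m>1$ the diffusion degenerates, and solutions can have compact support.
Solutions remain bounded if $m>2-\frac2n$, while blow-up is possible for every mass if $m<2-\frac2n$ (\cite{Sug}, \cite{CW}).

Attraction can hold the support back or push it inwards.
Kim and Yao \cite{KY} and Stevens and Winkler \cite{StW} found radial solutions that stay localized.
Fischer \cite{Fis} proved that the support may initially shrink.
Fuest and Heihoff \cite{FH} identified the profile of $u_0$ near the edge of its support that separates initial shrinking from initial expansion.
Their theorem also covers $m<2-\frac2n$, but only describes a short time interval.
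It leaves open whether shrinking can continue until the support is a single point, and how this would happen.

These questions are part of a basic problem about blow-up: when does a positive amount of mass gather at one point, and by which mechanism?
For $m=1$ and $n=2$, every blow-up produces Dirac masses \cite{SS}.
For $m=2-\frac2n>1$, there are self-similar solutions that do so (\cite{BL}, \cite{SV}).
For $m=1$ and $n\ge3$, a large class of radially decreasing solutions produces none \cite{SoW}.
On the other hand, Herrero, Medina and Vel\'azquez \cite{HMV} discovered that a spherical shell can fall into the origin like an imploding Burgers shock; see also \cite{Bre}.
Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN} constructed such single-shell solutions in $\R^n$ for all $n\ge3$ and proved their radial stability.
Dirac singularities for $m=1$ are also studied in \cite{Flu}.
To our knowledge, it has not been decided whether other mechanisms exist, even for $m=1$.

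\paragraph{Main results.}
Throughout, we assume that
\begin{equation}\label{ass}
n\ge3,\quad 1\le m<2-\tfrac2n,\quad u_0\not\equiv0\text{ is nonnegative, radial and H\"older continuous on }\overline\Omega .
\end{equation}
Let $u$ be the radial weak solution of \eqref{ks} and $T$ its maximal existence time (Lemma~\ref{lm:ex}).
If $T<\infty$, the \emph{aggregated mass} is
\[
M_*:=\lim_{r\searrow0}\limsup_{t\nearrow T}\int_{B_r}u(\cdot,t).
\]
Let $\Theta:\R\to[-1,1]$ be the nondecreasing solution of $\Theta'=(1-\Theta^2)^{1/m}$ with $\Theta(0)=0$, and put $Q:=\Theta'$.
Thus $Q=\cosh^{-2}$ if $m=1$, and $Q$ has compact support if $m>1$.

\begin{theorem}\label{th:class}
Assume \eqref{ass} and $T<\infty$.
Then there are an integer $k\ge0$ and $M_1,\dots,M_k>0$ with $M_1+\dots+M_k=M_*$ such that the following holds.
Put $\overline M_i:=M_1+\dots+M_{i-1}+\frac12M_i$, let $r_i(t)$ be the smallest radius with $\int_{B_{r_i(t)}}u(\cdot,t)=\overline M_i$, and set
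\[
h_i(t):=\left(\frac{mM_i^2}{8|\partial B_{r_i(t)}|^2}\right)^{\frac1m},\qquad
\ell_i(t):=\frac{M_i}{2h_i(t)|\partial B_{r_i(t)}|}.
\]
Then $|B_{r_i(t)}|/(T-t)\to\overline M_i$ as $t\nearrow T$, and
\begin{equation}\label{expansion}
u(x,t)=\sum_{i=1}^kh_i(t)\,Q\!\left(\frac{|x|-r_i(t)}{\ell_i(t)}\right)+o\!\left(|x|^{-\frac{2(n-1)}m}\right)
\qquad\text{as }(x,t)\to(0,T).
\end{equation}
\end{theorem}

For degenerate diffusion all of these configurations occur, and they can take the whole support with them.

\begin{theorem}\label{th:ex}
Let $n\ge3$ and $1<m<2-\frac2n$.
We say that $u$ \emph{collapses completely with masses $M_1,\dots,M_k$} if $T<\infty$, if for each $t<T$ the support of $u(\cdot,t)$ consists of $k$ disjoint annuli carrying these masses, and if uniformly on the $i$-th annulus
\[
|B_{|x|}|=\overline M_i\,(T-t)\bigl(1+O((T-t)^\alpha)\bigr),\qquad \alpha:=\tfrac1m\bigl(2-\tfrac2n-m\bigr).
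\]
\begin{enumerate}
\item For all $M,\theta>0$ there is $r_*>0$ with the following property.
If $u_0$ as in \eqref{ass} has mass $M$ and support in $B_{r_*}$, and if
\begin{equation}\label{cond}
\theta\left(\int_{B_{|x|}}u_0\int_{\Omega\setminus B_{|x|}}u_0\right)^{\frac2{m+1}}\le|x|^{\frac{2(n-1)}m}u_0(x)\le\frac1\theta\qquad\text{in }\Omega,
\end{equation}
then $u$ collapses completely with the single mass $M$.
\item For all $k\ge1$ and $M_1,\dots,M_k>0$ there is $u_0$ as in \eqref{ass} such that $u$ collapses completely with masses $M_1,\dots,M_k$.
\end{enumerate}
\end{theorem}

For linear diffusion in low dimensions, shells account for all radial blow-up of type~II.

\begin{theorem}\label{th:rates}
Assume \eqref{ass} with $m=1$ and $3\le n\le9$, and let $T<\infty$.
\begin{enumerate}
\item If $M_*=0$, then $1\le(T-t)\|u(\cdot,t)\|_\infty\le C$ for some $C>0$ and all $t<T$.
\item If $M_*>0$, then $\|u(\cdot,t)\|_\infty/\max_ih_i(t)\to1$. In particular, $(T-t)^{2-\frac2n}\|u(\cdot,t)\|_\infty$ has a positive finite limit.
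\end{enumerate}
\end{theorem}

\begin{remark}
Condition \eqref{cond} only restricts the size of $u_0$, so no fine tuning is involved.
Given $0<\nu\le\frac2{m-1}$, it holds with $\theta$ independent of small $r_0$ for all data comparable to
\[
\ell^{-1}\bigl(1-\ell^{-2}(|x|^n-r_0^n)^2\bigr)_+^\nu,\qquad \ell=r_0^{\frac{2(n-1)}m}.
\]
By \cite[Theorem~1.1]{FH}, the outer edge of the support initially expands if $\nu<\frac1{m-1}$ and shrinks if $\nu>\frac1{m-1}$.
In both cases the support ends as a point.
\end{remark}

\begin{remark}
We compare Theorems~\ref{th:class} and~\ref{th:rates} with earlier work on $m=1$.
\begin{enumerate}
\item For $k=1$, formula \eqref{expansion} gives the profile and rate of \cite{HMV} and \cite{CGMN}.
Those papers construct particular solutions, whereas Theorem~\ref{th:class} applies to all radial solutions.
\item Mizoguchi and Senba \cite{MS11} gave a sufficient condition on radial solutions for type~I blow-up when $3\le n\le9$.
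By Theorem~\ref{th:rates}, the condition $M_*=0$ is necessary and sufficient.
Some restriction on $n$ is to be expected, since other type~II solutions exist for $n\ge11$ \cite{MS07}.
\end{enumerate}
\end{remark}

\begin{remark}
Radial symmetry is used throughout.
Outside the range of Theorem~\ref{th:rates}, we do not describe blow-up with $M_*=0$ beyond the bound in \eqref{expansion}.
\end{remark}

\paragraph{Strategy of the proof.}
As in \cite{JL}, \cite{StW} and \cite{FH}, we pass to the mass accumulation function $w(s,t)$, where $s=|x|^n$.
In the region $s\sim T-t$ it solves a Burgers equation with vanishing viscosity.
This observation goes back to \cite{HMV} and \cite{Bre}.

We first regard $P\approx\frac{n^2}m|x|^{2n-2}u^m$ as a function of the enclosed mass $\omega=w$.
Up to small errors, $P$ then solves $\dot P=mPu(1+P_{\omega\omega})$, so parabolas in $\omega$ are barriers.
The resulting bound on $P$ makes the viscous errors summable over dyadic time scales.
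Hence $w(\sigma(T-t),t)$ converges to a single self-similar solution of the Burgers equation.
Such solutions are indexed by closed sets $K$ of mass levels, and the gaps of $K$ are the shells.

The main point is that $K$ is finite.
This excludes infinitely many shells, and also the uniform collapse of a solid ball.
The function $\Psi=s-(T-t)w$ solves a linear parabolic equation, has boundedly many sign changes, and tends to zero in the collapsing region.
We show that this linear equation preserves oscillations placed at the levels in $K$.
A small perturbation of $\Psi$ would therefore violate Sturm's theorem if $K$ were infinite.

\paragraph{Plan of the paper.}
Section~\ref{sec:ex} collects the solution theory, and Section~\ref{sec:mass} derives the equation and the upper bound for $P$.
Section~\ref{sec:blow} analyses the blow-up.
Theorems~\ref{th:class}, \ref{th:ex} and~\ref{th:rates} are proved in Sections~\ref{sec:p1}, \ref{sec:p2} and~\ref{sec:p3}.

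\paragraph{Notation.}
We put $\gamma:=2-\frac2n$, $\kappa:=\gamma-m$ and $\Lambda:=\mu R^n$, so that $0<\alpha=\frac\kappa m\le\kappa<1$.
We write $\lambda:=T-t$ and $\lambda_j:=T-t_j$.
The positive constants $c$ and $C$ may change from line to line.

\section{Local existence and approximation by positive solutions}\label{sec:ex}
Radial weak solutions are understood as in \cite[Section~2]{FH}.
That is, $u\ge0$ is locally bounded on $\overline\Omega\times[0,T)$, we have $u^m\in L^2_{\rm loc}([0,T);W^{1,2}(\Omega))$, and the equations hold when tested with functions in $C_c^\infty(\overline\Omega\times[0,T))$.

We use the following interior estimate; see \cite[Theorem~4.1]{KZ}, or \cite{LSU} if $m=1$.
\begin{itemize}
\item[(H)] If $U\ge0$ is a bounded weak solution of $U_t=\nabla\cdot(U^{m-1}\nabla U-Ub)$ in $B_2\times(-2,0]$, then a H\"older norm of $U$ on $B_1\times[-1,0]$ is bounded in terms of $n$, $m$, $\|U\|_\infty$ and $\|b\|_\infty$.
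\end{itemize}

\begin{lemma}\label{lm:ex}
Assume \eqref{ass}. There are a maximal $T\in(0,\infty]$ and a unique radial weak solution $u$ on $[0,T)$, and $\|u(\cdot,t)\|_\infty\to\infty$ as $t\nearrow T$ if $T<\infty$.
The solution is H\"older continuous on $\overline\Omega\times[0,T']$ for each $T'<T$, smooth where $u>0$ and $t>0$, and positive if $u_0$ is.

If data $u_{0j}$ of the same mass are bounded in a H\"older space and converge uniformly to $u_0$, then the corresponding solutions exist on $[0,T']$ for large $j$ and converge to $u$ uniformly there.
\end{lemma}

\begin{proof}
Local existence is shown in \cite[Lemmas~2.1 and~2.3]{StW} for $m>1$ and in \cite{JL} for $m=1$.
Comparison with $y'=y^2$ keeps $u$ below $\|u_0\|_\infty+1$ for a time depending only on $\|u_0\|_\infty$.
H\"older estimates up to the boundary and the initial time are given in \cite{Bla}.
Smoothness where $u>0$ follows from parabolic regularity.
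Positive data yield classical solutions with $u\ge e^{-\mu t}\min u_0$.

Given two radial solutions with the same data, test the difference of the equations with $z=v_1-v_2$.
Since $\nabla z=0$ on $\partial\Omega$, this gives
\[
\frac12\frac d{dt}\int_\Omega|\nabla z|^2\le\int_\Omega\Bigl(u_1-\frac12\Delta v_2\Bigr)|\nabla z|^2+\int_\Omega D^2v_2\nabla z\cdot\nabla z .
\]
Radial symmetry gives $|D^2v_2|\le C\|u_2\|_\infty$, so Gronwall's lemma proves uniqueness.
The last assertion follows from uniqueness and the Arzel\`a--Ascoli theorem, applied on successive intervals of fixed length.
\end{proof}

By \emph{approximations on $[t',t'']\subset[0,T)$} we mean the solutions starting at time $t'$ from $(1-\frac1j)u(\cdot,t')+\frac\mu j$.
They are positive and classical, have the same $\mu$, and converge uniformly to $u$ on $\overline\Omega\times[t',t'']$.

\section{Mass accumulation functions}\label{sec:mass}
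The function $w(s,t):=|B_1|^{-1}\int_{B_{s^{1/n}}}u(\cdot,t)$ satisfies $0\le w\le\Lambda$ and $w_s=u$.
For positive solutions,
\[
w_t=n^2s^\gamma w_s^{m-1}w_{ss}+ww_s-\mu sw_s .
\]
To remove the last term, fix a reference time $t_*$ and introduce
\begin{equation}\label{change}
\tilde s=Es,\qquad \tilde t=t_*-\frac{E-1}\mu,\qquad\text{where }E=e^{\mu(t_*-t)}.
\end{equation}
\emph{Unless stated otherwise, we work in these variables, drop the tildes, and again write $u=w_s$ and $r=s^{1/n}$.}
The equation becomes
\begin{equation}\label{weq}
\cL w=0,\qquad \cL:=\partial_t-Du^{m-1}\partial_s^2-w\partial_s,\qquad D:=d(t)s^\gamma,
\end{equation}
with $d(t)=n^2(1+\mu(t_*-t))^{-\kappa}$.
We only consider $|t-t_*|\le\frac1{3\mu}$.
Then $\frac{n^2}2\le d\le2n^2$ and $0\le d'\le C$, and the domain contains $[0,\frac12R^n]$.

Define
\[
P:=\frac{Du^m}m,\qquad W(s,t):=\int_0^sw(s',t)\,ds',\qquad N(s,t):=\gamma\int_0^s\frac{P(s',t)}{s'}\,ds'\ge0 .
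\]
The function $W$ is convex in $s$. Integrating \eqref{weq} gives
\begin{equation}\label{HJ}
W_t=\tfrac12w^2+P-N .
\end{equation}
By approximation this holds for every solution, and all terms are continuous.

Where $u>0$ we also use $\omega=w(s,t)$ as a coordinate, with inverse $s=S(\omega,t)$.
A dot denotes the time derivative at fixed $\omega$.
If a level set $\{w(\cdot,t)=\omega\}$ is an interval, then $P=0$ and $N$ is constant on it.
So $P$ and $N$ are continuous functions of $(\omega,t)$ at all levels.
For fixed $s_1$, let
\[
Z(\omega,t):=\max_{0\le s\le s_1}\bigl(\omega s-W(s,t)\bigr).
\]
For $0\le\omega\le w(s_1,t)$ the maximum is attained where $w=\omega$, and \eqref{HJ} yields
\begin{equation}\label{Zeq}
\dot Z=-\tfrac12\omega^2-P+N .
\end{equation}

\begin{lemma}\label{lm:Peq}
Wherever $u>0$ and $s>0$, we have
\begin{equation}\label{Peq}
\frac{\dot P}{mPu}=1+P_{\omega\omega}+\eps\Bigl(\gamma P\eps-\gamma P_\omega-\frac{\gamma\omega}m+\frac{sd'}{md}\Bigr),
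\qquad \eps:=\frac1{su}=\Bigl(\frac d{mP}\Bigr)^{\frac1m}s^\alpha .
\end{equation}
In particular,
\begin{equation}\label{Plow}
\dot P\ge P\Bigl(mu(1+P_{\omega\omega})-\frac\gamma s\bigl(m|P_\omega|+\omega\bigr)\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $y=u^m/m$. By \eqref{weq},
\[
\dot S=-\omega-Dy_\omega=-\omega-P_\omega+\gamma P\eps .
\]
Differentiating in $\omega$ and using $S_\omega=1/u$ gives $\dot y=u^{m+1}(1+P_{\omega\omega}-\gamma(P\eps)_\omega)$.
Insert this and $(P\eps)_\omega=(1-\frac1m)\eps P_\omega+\alpha P\eps^2$ into $\dot P=D\dot y+P(d'/d+\gamma\dot S/S)$.
\end{proof}

\begin{lemma}\label{lm:up}
For each $\delta\in(0,\frac12)$ there is $s_\delta>0$ with the following property.
Let $0<s_0\le s_\delta$, and suppose that $w$ is defined and takes values in $[\omega_-,\omega_+]\subset[0,\Lambda]$ on the box
\[
[(1-\delta)s_0,(1+\delta)s_0]\times[t_0-\delta s_0,t_0].
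\]
Then $P\le\frac12(w-\omega_-)(\omega_+-w)+\delta$ at $(s_0,t_0)$.
\end{lemma}

\begin{proof}
Put $\delta'=\delta/(1+\Lambda^2)$ and
\[
F(\omega)=\tfrac{1+\delta'}2(\omega-\omega_-)(\omega_+-\omega)+\delta',\qquad
\zeta=\Bigl(1-\frac{(s-s_0)^2}{\delta^2s_0^2}\Bigr)\Bigl(1-\frac{t_0-t}{\delta s_0}\Bigr).
\]
It suffices to show that $\zeta^2P<F(w)$ on the box.
This is true on its parabolic boundary.
Otherwise consider a first contact point.
There $u>0$, and $\overline P=F\zeta^{-2}$ touches $P$ from above.

Since $P\ge\delta'\zeta^{-2}$ and $m\le2$, we have $\eta:=\eps/\zeta\le Cs_0^\alpha$, with constants depending on $\delta$.
Hence $\zeta_\omega=\zeta_s/u=O(\eta\zeta)$ and $P_\omega/P=O(1)$.
It follows that $u_\omega/u=O(1)$, that $\zeta_{\omega\omega}=O(\eta\zeta)$, and that $\dot S=O(\zeta^{-2})$.
Therefore
\[
P_{\omega\omega}\le\overline P_{\omega\omega}=\zeta^{-2}\bigl(-1-\delta'+O(\eta)\bigr),\qquad
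\frac{\dot P}{mPu}\ge-\frac{2(\zeta_t+\zeta_s\dot S)}{mu\zeta}=O(\eta)\zeta^{-2}.
\]
The last term in \eqref{Peq} is also $O(\eta)\zeta^{-2}$.
As $\zeta\le1$, equation \eqref{Peq} gives $\delta'\le C\eta$, which is false for small $s_0$.
\end{proof}

Finally, $N=\gamma\int_0^wP\eps\,d\omega$ and $P\eps\le CP^{1-1/m}s^\alpha$. Thus
\begin{equation}\label{Nb}
P\le C\text{ on }[0,s]\qquad\text{implies}\qquad N(s,t)\le C's^\alpha .
\end{equation}

\section{Behaviour near the blow-up time}\label{sec:blow}
In this section $T<\infty$ and $t_*=T$.
By Lemma~\ref{lm:up} and \eqref{Nb}, we can fix $s_1>0$ and $t_1<T$ with $(\Lambda+1)\lambda_1<s_1$ and
\begin{equation}\label{basic}
P\le C,\qquad N\le Cs^\alpha\qquad\text{on }[0,s_1]\times[t_1,T).
\end{equation}
By \eqref{HJ}, $W$ is Lipschitz continuous there and extends to $t=T$.
By convexity,
\[
a:=W_s(0+,T)=\limsup_{(s,t)\to(0,T)}w(s,t)=\frac{M_*}{|B_1|}.
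\]
We also set
\[
\Phi:=sw-W-\tfrac\lambda2w^2=Z(w,t)-\tfrac\lambda2w^2 .
\]

\subsection{The limit on the scale $s\sim T-t$}
\begin{lemma}\label{lm:conv}
We have $\Phi\ge-C\lambda^{1+\alpha}$ on $[0,s_1]\times[t_1,T)$.
Moreover, $\lambda^{-1}W(\sigma\lambda,t)$ converges as $t\nearrow T$, locally uniformly in $\sigma\ge0$, to a convex function $V(\sigma)$.
\end{lemma}

\begin{proof}
Along the segment from $(y,t)$ to $(0,T)$, the time derivative of $W$ is
\[
W_t-\frac y\lambda w\ge-\frac{y^2}{2\lambda^2}-Cy^\alpha .
\]
Since $W(0,T)=0$, we get $W(y,t)\le\frac{y^2}{2\lambda}+Cy^\alpha\lambda$.
Taking $y=\lambda\omega$ in the definition of $Z$ proves the bound on $\Phi$.

Now fix $\sigma>0$, let $\lambda$ be small, and let $\theta\in[\frac12,1]$.
Put $s=\sigma\lambda$, $t'=T-\theta\lambda$ and $\eta=\lambda^{1+\alpha/2}$, and define
\[
G(\tau):=\max_{0\le y\le s_1}\Bigl(W(y,\tau)-\frac{(y-\theta s)^2}{2(t'+\eta-\tau)}\Bigr),\qquad t\le\tau\le t'.
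\]
A maximizer satisfies $y=\theta s+w\,(t'+\eta-\tau)\le C\lambda$ and $u\le1/\eta$.
By \eqref{HJ}, for almost every $\tau$,
\[
G'\le P\le C\lambda^\gamma\eta^{-m}=C\lambda^{\kappa/2}.
\]
Hence $W(\theta s,t')\le G(t')\le G(t)+C\lambda^{1+\alpha/2}$.

Let $y$ be a maximizer at time $t$, and write $p=w(y,t)$ and $L=(1-\theta)\lambda+\eta$.
Then $y=\theta s+pL$ and $G(t)=W(y,t)-\frac12p^2L$.
Convexity and the bound on $\Phi$ give, respectively,
\[
W(y,t)\le W(s,t)+p(y-s),\qquad W(y,t)\le py-\tfrac\lambda2p^2+C\lambda^{1+\alpha}.
\]
Adding these with weights $\theta$ and $1-\theta$ yields $G(t)\le\theta W(s,t)+\frac12p^2\eta+C\lambda^{1+\alpha}$. Thus
\[
\frac{W(\sigma\theta\lambda,T-\theta\lambda)}{\theta\lambda}\le\frac{W(\sigma\lambda,T-\lambda)}\lambda+C\lambda^{\alpha/2}.
\]
The errors are summable over dyadic values of $\lambda$, and $W\ge0$, so the limit exists.
Convergence is locally uniform because the rescaled functions are $\Lambda$-Lipschitz.
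\end{proof}

\begin{lemma}\label{lm:K}
There is a closed set $K\subset[0,a]$ containing $0$ and $a$ such that
\[
V(\sigma)=\max_{\omega\in K}\bigl(\omega\sigma-\tfrac12\omega^2\bigr).
\]
Define $\Pi(\omega):=\frac12(\omega-\omega')(\omega''-\omega)$ on each component $(\omega',\omega'')$ of $[0,a]\setminus K$, and $\Pi:=0$ elsewhere.
Then, as $t\nearrow T$,
\begin{align}
w(\sigma\lambda,t)&\to V'(\sigma)&&\text{if $\sigma$ has a unique nearest point in $K$, which is then $V'(\sigma)$,}\label{wlim}\\
\lambda^{-1}Z(\omega,t)-\tfrac12\omega^2&\to\Pi(\omega)&&\text{if }0\le\omega<a.\label{Zlim}
\end{align}
\end{lemma}

\begin{proof}
For $\tau<0$, the functions $\lambda^{-1}W(\lambda\sigma,T+\lambda\tau)$ converge locally uniformly to $|\tau|V(\sigma/|\tau|)$ as $\lambda\to0$.
By convexity their $\sigma$-derivatives converge almost everywhere.
Moreover $\int_0^sP\le sN/\gamma\le Cs^{1+\alpha}$, so the rescaled $P$ and $N$ tend to zero in $L^1_{\rm loc}$.
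Equation \eqref{HJ} therefore gives $\sigma V'-V=\frac12V'^2$ almost everywhere.

At such a point the tangent line of $V$ is $\sigma\mapsto\omega\sigma-\frac12\omega^2$, where $\omega$ is the slope.
Let $K$ be the closure of the set of these slopes.
The formula for $V$ follows, and $V(0)=0$ forces $0\in K$.
From $|W(s,t)-W(s,T)|\le C\lambda$ we get $|V(\sigma)-a\sigma|\le C$, so $\max K=a$.

Convergence of convex functions gives \eqref{wlim}.
For $\omega<a$, the maximizers in $Z(\omega,t)$ eventually lie below $(\Lambda+1)\lambda$.
Hence $\lambda^{-1}Z(\omega,t)$ tends to the Legendre transform of $V$, which is $\frac12\omega^2+\Pi(\omega)$.
\end{proof}

\subsection{Finiteness of $K$}
The function $\Psi:=s-\lambda w$ satisfies $\cL\Psi=0$ where $u>0$.
Also $\Psi(0,t)=0$ and $\Psi(s_1,t)>0$ for $t\ge t_1$.
Call $t\in(t_1,T)$ \emph{regular} if $\Psi_s(\cdot,t)\ne0$ at every zero of $\Psi(\cdot,t)$ in $[0,s_1]$.

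Write $\ub:=w/s$ for the mean density.
If $\phi=s\varphi$ and $\varphi$ is regarded as a radial function of $x\in\R^{n+2}$ with $|x|=r$, then $\cL\phi=0$ becomes
\begin{equation}\label{lift}
\varphi_t=\frac d{n^2}u^{m-1}\Delta\varphi+\ub\Bigl(\frac1nx\cdot\nabla\varphi+\varphi\Bigr).
\end{equation}
This equation is regular at the origin if $u>0$ there.

\begin{lemma}\label{lm:reg}
All but countably many $t\in(t_1,T)$ are regular.
\end{lemma}

\begin{proof}
Let $z=\Psi/s=1-\lambda\ub$, viewed as an even function of $r$.
A time that is not regular produces a point with $z=z_r=0$.
There $u=1/\lambda>0$, so near this point both $z$ and $\ub$ solve \eqref{lift}.
Since $u=\ub+\frac1nx\cdot\nabla\ub$, the equation for $\ub$ is an analytic quasilinear parabolic equation.
Smooth solutions of such equations are analytic in space \cite{Fri}.

The zeros of $z(\cdot,t)$ of infinite order thus form an open and closed set.
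This set is empty because $\Psi(s_1,t)>0$.
At a zero of exact order $q\ge2$, equation \eqref{lift} gives $\partial_t\partial_r^{q-2}z\ne0$.
(At $r=0$, use $\Delta r^q=q(q+n)r^{q-2}$.)
The map $(r,t)\mapsto(\partial_r^{q-2}z,\partial_r^{q-1}z)$ then has an invertible Jacobian.
So the zeros of exact order $q$ are isolated in the $(r,t)$-plane, and there are only countably many.
\end{proof}

We use Sturm's theorem in the following form, which rests only on the maximum principle \cite{Mat}.
Let $\cL$ be the operator of a positive solution, and let $z$ be continuous on $[0,s_1]\times[t',t'']$ with $\cL z=0$ inside, $z(0,\cdot)=0$ and $z(s_1,\cdot)>0$.
Then $z(\cdot,t'')$ has at most as many sign changes as $z(\cdot,t')$.

\begin{lemma}\label{lm:finite}
The set $K$ is finite.
\end{lemma}

\begin{proof}
\emph{Step 1: the zeros of $\Psi$.}
Fix a regular time, and let $\nu$ be the number of zeros of $\Psi$ in $(0,s_1)$ at that time.
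The approximations starting there converge in $C^1([0,s_1])$ at the level of $\Psi$.
Sturm's theorem then shows that $\Psi$ has at most $\nu$ zeros in $(0,s_1)$ at every later regular time.

Suppose that $K$ is infinite, and choose $\omega_1<\dots<\omega_{\nu+2}$ in $K\cap(0,a)$.
Take a small $\rho>0$ and $g\in C_c^\infty((0,a))$ with $|g|\le1$ and $g=(-1)^i$ on $[\omega_i-\rho,\omega_i+\rho]$.
We shall choose a regular time $t_2$ close to $T$, then $\delta>0$, and then $t_3\in(t_2,T)$.

In Steps 2 and 3, the symbols $w$, $\Phi$, $\Psi$, $\cL$ and so on refer to a sufficiently accurate approximation on $[t_2,t_3]$.
For it, $\Phi\ge-C\lambda^{1+\alpha}$ still holds, with $C$ independent of $t_2$ and $t_3$.
Using \eqref{lift}, we solve
\[
\cL\phi=0,\qquad \phi(\cdot,t_2)=g(w(\cdot,t_2)),\qquad \phi(0,\cdot)=\phi(s_1,\cdot)=0 .
\]
Then $|\phi|\le1$.

\emph{Step 2: the oscillation of $\phi$ persists.}
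We work in the wedge $0\le s\le(\Lambda+1)\lambda$, $t_2\le t\le t_3$.
From \eqref{weq} and \eqref{HJ} we compute
\[
\cL(sw)=-w^2-2mP,\qquad \cL W=-\tfrac12w^2-(m-1)P-N,\qquad \cL(\tfrac12w^2)=-mPu .
\]
Hence $\cL\Phi=\lambda mPu-(m+1)P+N$. As $N\ge0$,
\[
\cL\Bigl(\tfrac12(w-\omega_i)^2+\frac{2\Phi}\lambda\Bigr)\ge\frac P\lambda\bigl(m\lambda u-2(m+1)\bigr)+\frac{2\Phi}{\lambda^2}\ge-C\lambda^{\alpha-1}.
\]
For the last inequality, note that the first term is negative only where $\lambda u\le4$, and there $P\le C\lambda^\kappa$.
So for a large constant $C_1$, independent of $t_2$ and $t_3$, the function
\[
\Xi_i:=\tfrac12(w-\omega_i)^2+\frac{2\Phi}\lambda+C_1(2\lambda_2^\alpha-\lambda^\alpha)
\]
satisfies $\cL\Xi_i\ge0$ and $\Xi_i\ge\frac12(w-\omega_i)^2$.

By \eqref{wlim}, we have $|w-\omega_i|\ge\rho$ on both lateral sides of the wedge if $t_2$ is close to $T$.
Therefore
\[
(-1)^i\phi\ge1-4\rho^{-2}\,\Xi_i
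\]
holds on the parabolic boundary of the wedge, and hence throughout it.
Since $\omega_i\in K$, we have $\Pi(\omega_i)=0$.
By \eqref{Zlim}, if $t_2$ is close enough to $T$, then $\Xi_i\le\rho^2/8$ at the point where $w=\omega_i$ and $t=t_3$, whatever $t_3$ is.
At that point $(-1)^i\phi\ge\frac12$.

\emph{Step 3: contradiction.}
Fix such a regular time $t_2$.
The zeros at time $t_2$ are simple, and the approximations converge in $C^1$.
So there is $\delta>0$, independent of $t_3$, such that $\Psi+\delta\phi$ has at most $\nu$ sign changes at time $t_2$ for all sufficiently accurate approximations.
Choose $t_3$ with $(\Lambda+1)\lambda_3<\delta/2$.
Then $|\Psi|<\delta/2$ in the wedge at time $t_3$.
By Step~2, $\Psi+\delta\phi$ has at least $\nu+1$ sign changes at that time.
This contradicts Sturm's theorem.
\end{proof}

From now on we write
\[
K=\{0=\omega_0<\omega_1<\dots<\omega_k=a\},\qquad \sigma_i:=\tfrac12(\omega_{i-1}+\omega_i).
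\]
The limit in \eqref{wlim} is a step function that jumps from $\omega_{i-1}$ to $\omega_i$ at $\sigma_i$.

\subsection{The profile of the shells}
\begin{lemma}\label{lm:profile}
We have $P-\Pi(w)\to0$ as $(s,t)\to(0,T)$.
\end{lemma}

\begin{proof}
\emph{Step 1: upper bound.}
Consider points tending to $(0,T)$ along which $s/\lambda\to\sigma\in[0,\infty]$.
On the corresponding boxes of Lemma~\ref{lm:up}, the ratio $s/\lambda$ asymptotically lies in $[\frac{(1-\delta)\sigma}{1+\delta\sigma},(1+\delta)\sigma]$.
For small $\delta$ this interval contains at most one $\sigma_i$.
By \eqref{wlim} and the definition of $a$, the range of $w$ on the boxes lies within $o(1)$ of one interval $[\omega_{i-1},\omega_i]$, or of $\{0\}$ if $k=0$.
Lemma~\ref{lm:up} gives $\limsup(P-\Pi(w))\le\delta$, and $\delta$ is arbitrary.

\emph{Step 2: convergence along a sequence.}
For $0<\omega<a$ we have $Z(\omega,T)=0$.
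So \eqref{Zeq}, \eqref{basic} and \eqref{Zlim} give
\[
\frac1\lambda\int_t^TP(\omega,\tau)\,d\tau\to\Pi(\omega).
\]
Together with Step~1, this yields times $t_j\nearrow T$ with $P(\cdot,t_j)\to\Pi$ in $L^1(0,a)$.

The functions $P(\cdot,t)$ are also equicontinuous on compact subsets of $(\omega_{i-1},\omega_i)$ as $t\nearrow T$.
To see this, let $s_0=r_0^n$ correspond to such a level, and put $\ell=s_0^{1+\alpha}$.
In the original variables, with $|x_0|=r_0$, the function
\[
U(x',t')=\ell\,u(x_0+\ell r_0^{1-n}x',\,t+\ell t')
\]
solves the equation in (H) with drift $r_0^{n-1}\nabla v$.
This drift is bounded, and $U$ is bounded by \eqref{basic}.
Hence $P$ has a uniform modulus of continuity in $(s-s_0)/\ell$.
Since $d\omega=u\,ds$, it has a uniform modulus in $\omega$ wherever $P\ge\delta$, for any fixed $\delta>0$.
This proves equicontinuity.
Thus $P(\cdot,t_j)\to\Pi$ locally uniformly in each $(\omega_{i-1},\omega_i)$.

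\emph{Step 3: lower bound.}
Let $\theta\in(0,1)$, $\delta>0$ and $I=\{\omega\in[\omega_{i-1},\omega_i]:\theta\Pi(\omega)\ge\delta\}$.
For $\omega\in I$ and $t$ near $T$ we have $c\lambda\le S\le C\lambda$.
For large $j$, compare the approximations starting at $t_j$ with
\[
\underline P=\theta\Pi(\omega)-\delta-C_2(\lambda_j^\kappa-\lambda^\kappa)\qquad\text{on }I .
\]
We have $P>\underline P$ at time $t_j$ by Step~2, and at the endpoints of $I$ by positivity.
At a first contact point, \eqref{Plow} gives
\[
-C_2\kappa\lambda^{\kappa-1}\ge\dot P\ge P\bigl(m(1-\theta)u-C/\lambda\bigr)\ge-C_\theta\lambda^{\kappa-1}.
\]
The last inequality holds because $P\le C_\theta\lambda^\kappa$ wherever the bracket is negative.
This is impossible for large $C_2$.
So $P\ge\underline P$ on $I\times[t_j,T)$, while $P\ge\theta\Pi-\delta$ is trivial at the remaining levels.
Let $j\to\infty$, then $\delta\to0$ and $\theta\to1$.
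\end{proof}

\section{Proof of Theorem~\ref{th:class}}\label{sec:p1}
Put $M_i:=|B_1|(\omega_i-\omega_{i-1})$, so that $\overline M_i=|B_1|\sigma_i$ and $\sum_iM_i=M_*$.
The change of variables \eqref{change} multiplies $s$, $\lambda$ and $u$ by factors tending to $1$.
In the original variables, \eqref{wlim} therefore gives $|B_{r_i(t)}|/\lambda\to\overline M_i$, and Lemma~\ref{lm:profile} reads
\begin{equation}\label{ode}
\frac{n^2}m|x|^{2n-2}u^m=\Pi(w)+o(1)\qquad\text{as }(x,t)\to(0,T).
\end{equation}
Since $m<\gamma$, we have $\ell_i=o(r_i)$. Let
\[
\Theta_{i,t}(\xi):=\frac2{M_i}\Bigl(\int_{B_{r_i+\ell_i\xi}}u(\cdot,t)-\overline M_i\Bigr).
\]
For bounded $\xi$, \eqref{wlim} shows that $|\Theta_{i,t}|\le1+o(1)$, and \eqref{ode} gives
\[
\Theta_{i,t}'=\frac u{h_i}+o(1)=(1-\Theta_{i,t}^2)_+^{1/m}+o(1).
\]
As $\Theta_{i,t}(0)=0$, it follows that $\Theta_{i,t}\to\Theta$ in $C^1_{\rm loc}(\R)$.
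This proves \eqref{expansion} wherever one of the variables $\xi_i=(|x|-r_i)/\ell_i$ is bounded.

If $|\xi_i|\ge L$ for all $i$, then monotonicity of $w$ gives $\Pi(w)\le CQ(L)^m+o(1)$.
Also
\[
|x|^{\frac{2(n-1)}m}h_iQ(\xi_i)\le C(1+|\xi_i|)^{\frac{2(n-1)}m}Q(\xi_i),
\]
and $Q$ decays at least exponentially.
Letting $L\to\infty$ completes the proof. \qed

\section{Proof of Theorem~\ref{th:ex}}\label{sec:p2}
Now $m>1$ and $t_*=0$.
Given $M_1,\dots,M_k$, put $\omega_i=(M_1+\dots+M_i)/|B_1|$, so that $\omega_k=\Lambda$.
Define $\Pi$ and $\sigma_i$ from these levels as above, and let $\beta:=\frac{2m}{m+1}$.
We take $s_1=s_*$ in the definition of $Z$ and set
\[
X_i(t):=\frac{Z(\omega_i,t)-Z(\omega_{i-1},t)}{\omega_i-\omega_{i-1}} .
\]
This is the mean position of the $i$-th portion of mass.

\begin{lemma}\label{lm:trap}
For each small $\theta>0$ there is $s_*>0$ with the following property.
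Suppose that $\theta\Pi(w)^\beta\le P\le1/\theta$ at $t=0$.
Then, as long as $w(s_*,t)=\Lambda$ and $t\le\frac1{3\mu}$, we have $P\le C$, and the support of $u(\cdot,t)$ is a union of intervals $[s_i^-,s_i^+]$ corresponding to the levels $[\omega_{i-1},\omega_i]$, with
\begin{equation}\label{width}
0<s_i^-\le X_i\le s_i^+\le s_i^-+C(s_i^-)^{1+\alpha}.
\end{equation}
While these intervals are disjoint,
\begin{equation}\label{Xeq}
|X_i'+\sigma_i|\le C(s_k^+)^\alpha .
\end{equation}
If $s_k^+\le s_*/2$ at some time $t'<T$, then $w(s_*,t)=\Lambda$ persists for a while after $t'$.
The constants depend only on $n$, $m$, $R$, $\theta$ and the $M_i$.
\end{lemma}

\begin{proof}
At a first contact of $P$ with $\theta^{-1}+1+\Lambda^2-\omega^2$, equation \eqref{Peq} would give $0\le-1+Cs_*^\alpha$.
So $P\le C$ if $s_*$ is small.

For small $\eta>0$, let $F=\theta(\Pi-\eta)^\beta$ on the interval where $\Pi>\eta$ in $(\omega_{i-1},\omega_i)$.
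If $\theta$ is small, then
\[
1+F''\ge\tfrac12+\theta\beta(\beta-1)(\Pi-\eta)^{\beta-2}\Pi'^2 .
\]
Since $\frac\beta m+\beta-2=0$ and $\Pi'\ne0$ near the endpoints, we get $F^{1/m}(1+F'')\ge c$, with $c$ independent of $\eta$.
Sufficiently accurate approximations satisfy $P>F$ initially and at the endpoints, and their levels in this interval lie in $s\le s_*$.
At a first contact point, \eqref{Plow} gives $1+F''\le C\eps\le Cs_*^\alpha F^{-1/m}$.
This is impossible for small $s_*$.
Passing to the limit and letting $\eta\to0$ yields $P\ge\theta\Pi^\beta$.

Now
\[
|\partial_\omega S^{-\alpha}|=\alpha\Bigl(\frac d{mP}\Bigr)^{\frac1m}\le C\,\Pi^{-\frac2{m+1}},
\]
which is integrable because $m>1$.
Thus $(s_i^-)^{-\alpha}-(s_i^+)^{-\alpha}\le C$, and \eqref{width} follows for small $s_*$.
If the intervals are disjoint, then $P=0$ at all levels $\omega_i$.
So \eqref{Zeq} and \eqref{Nb} give \eqref{Xeq}.

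For the last assertion we use a barrier of the type employed in \cite{StW} and \cite{FH}:
\[
\underline w=\Lambda-\eta-A\bigl(\tfrac34s_*+B(t-t')-s\bigr)_+^{\frac m{m-1}}.
\]
For large $A$ it is negative at $s=0$ and lies below accurate approximations at time $t'$.
At a first contact point we would have $\underline w_s=u>0$ and
\[
-B\underline w_s\ge w_t\ge-D\frac{(Am)^{m-1}}{(m-1)^m}\,\underline w_s,
\]
which is false for large $B$. Let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ex}]
(i) Here $k=1$, and \eqref{cond} is the hypothesis of Lemma~\ref{lm:trap} with a different $\theta$.
Take $s_*$ small and $r_*^n=s_*/4$.
By \eqref{width} and \eqref{Xeq}, we have $X_1'\le-\Lambda/4$ and $s_1^+\le2X_1\le s_*/2$ as long as the lemma applies.
It therefore applies on all of $[0,T)$, and $T\le s_*/\Lambda<\frac1{3\mu}$.

Since $P\le C$, blow-up requires $\liminf_{t\nearrow T}s_1^-=0$.
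Hence $X_1\to0$.
Integrating \eqref{Xeq} gives first $X_1\le C\lambda$ and then $X_1=\sigma_1\lambda+O(\lambda^{1+\alpha})$.
By \eqref{width}, the same holds for $s_1^\pm$.

(ii) We use a topological shooting argument.
Fix $\delta\in(0,\frac14)$ such that the intervals $[\sigma_i-2\delta,\sigma_i+2\delta]$ are disjoint and lie in $(0,\infty)$.
For small $T_0>0$ and $\xi\in[-1,1]^k$, let
\[
u_0=\sum_{i=1}^k\frac{c_i}\ell\Bigl(1-\frac{(s-(\sigma_i+\delta\xi_i)T_0)^2}{\ell^2}\Bigr)_+^{\frac1{m-1}},\qquad \ell=T_0^{1+\alpha},
\]
where $c_i$ makes the mass of the $i$-th summand equal to $M_i$.
Initially $P$ is comparable to $\Pi(w)$, uniformly in $T_0$ and $\xi$.
So Lemma~\ref{lm:trap} applies with fixed $\theta$ and $s_*$. Put
\[
Y_i(t):=\frac{X_i(t)-\sigma_i(T_0-t)}{\delta(T_0-t)},\qquad\text{so that }Y(0)=\xi .
\]

Let $T_0$ be small.
As long as $t<T_0$ and $|Y|_\infty\le\frac32$, estimate \eqref{width} shows that the shells are disjoint and lie in $c(T_0-t)\le s\le s_*/2$.
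So the solution can be continued, and \eqref{Xeq} gives
\[
(T_0-t)Y_i'=Y_i+O(T_0^\alpha/\delta).
\]
Thus $Y$ leaves the cube $[-1,1]^k$ transversally whenever it reaches its boundary.

Suppose that this happened before $T_0$ for every $\xi$.
By Lemma~\ref{lm:ex}, the exit point would depend continuously on $\xi$.
This would define a retraction of the cube onto its boundary, which is impossible.
So for some $\xi$ we have $|Y|_\infty\le1$ on $[0,T_0)$.
Then $T=T_0$, and \eqref{Xeq} and \eqref{width} give $s_i^\pm=\sigma_i\lambda+O(\lambda^{1+\alpha})$.

In both cases, undoing \eqref{change} changes the ratio $s/\lambda$ only by a factor $1+O(\lambda)$.
\end{proof}

\section{Proof of Theorem~\ref{th:rates}}\label{sec:p3}
Let $m=1$, $T<\infty$ and $t_*=T$.
Since $|\nabla v|\le Cr^{1-n}$ and mass is conserved, local parabolic estimates keep $u$ bounded away from the origin.
We need two further known facts.
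\begin{itemize}
\item[(Z)] (\cite{Ang}, \cite{CP}.) Let $z\not\equiv0$ be a radial solution of $z_t=\Delta z+b_1\,x\cdot\nabla z+b_2z$ with smooth radial coefficients in a ball or an annulus.
Suppose that on each boundary sphere $z$ vanishes either always or never.
Then the number of zeros in $r$ is finite after the initial time and does not increase.
In a ball it drops whenever $z(0,t)=0$.
(The first-order term is removed by multiplying $z$ by a positive function.)
\item[(D)] (\cite[Lemma~5.1]{PQS}.) If $f>0$ is continuous on $[0,T)$ and $\lambda f(t)$ is unbounded, there are $t_j\nearrow T$ with $\lambda_jf(t_j)\ge2j$ and $f(t)\le2f(t_j)$ for $|t-t_j|\le j/f(t_j)$.
\end{itemize}
The next lemma combines a local moment estimate as in \cite{BKZ} with the intersection argument of Matano and Merle \cite{MM}.

\begin{lemma}\label{lm:mean}
If $3\le n\le9$, then $\ub\le C/\lambda$.
\end{lemma}

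\begin{proof}
\emph{Step 1: a preliminary bound.}
For $s_2\le R^n/2$, let $\psi=(1-(s/s_2)^{2/n})_+^2$ and $y(t)=\int\psi u\,ds$.
Then
\[
(D\psi')'\ge-Cs_2^{-2/n}\psi,\qquad -\psi'\ge\frac4{ns_2}\psi,\qquad \int\psi wu\,ds\ge\frac12y^2 .
\]
Since $u_t=(Du_s)_s+(wu)_s$, we obtain $y'\ge\frac2{ns_2}y^2-Cs_2^{-2/n}y$.
As $y$ stays finite on $[t,T)$, this forces $y\le C(s_2/\lambda+s_2^{1-2/n})$.
Because $y\ge c\,w(s_2/2,t)$, we get
\begin{equation}\label{morrey}
\ub\le C(\lambda^{-1}+r^{-2}).
\end{equation}

\emph{Step 2: convergence to a steady state.}
For the rest of this proof we use the original variables, in which \eqref{morrey} remains valid.
In the ball of radius $R$ in $\R^{n+2}$,
\begin{equation}\label{meaneq}
\ub_t=\Delta\ub+(\ub-\mu)\bigl(\ub+\tfrac1nx\cdot\nabla\ub\bigr),\qquad \ub=\mu\text{ for }|x|=R .
\end{equation}
By (Z) applied to $\ub_t$, the function $\ub(0,\cdot)$ is monotone near $T$.

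Suppose the lemma is false.
Apply (D) to $f=\|\ub(\cdot,t)\|_\infty$, and put $f_j=f(t_j)$.
A subsequence of $f_j^{-1}\ub(f_j^{-1/2}y,\,t_j+\tau/f_j)$ converges locally smoothly to a solution $0\le U\le2$ of \eqref{meaneq} with $\mu=0$ on $\R^{n+2}\times\R$.
By \eqref{morrey}, the maximum points at $\tau=0$ stay bounded.
So $U(0,0)>0$ by the strong maximum principle.

Since $U(0,\cdot)$ is monotone, a limit of time translates of $U$ is a solution $U_\infty$ with $U_\infty(0,\cdot)$ equal to a positive constant.
Then $\partial_\tau U_\infty$ solves a linear radial equation and vanishes at the origin for all $\tau$.
As in Lemma~\ref{lm:reg}, this zero has infinite order for all but countably many $\tau$.
Analyticity gives $\partial_\tau U_\infty\equiv0$.

Thus $U_\infty$ is the mean density of $e^q$, where $q$ is a regular radial solution of $-\Delta q=e^q$ in $\R^n$.
For $3\le n\le9$, the function $r^2U_\infty=-nrq'$ oscillates infinitely often about $2n$ \cite{JoL}.

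\emph{Step 3: contradiction.}
In terms of $z=r^2\ub$, $\varsigma=\mu r^2$ and ${}'=d/d\log r$, steady states of the differential equation in \eqref{meaneq} solve
\[
z''+(n-4)z'-2(n-2)z+\tfrac1n(z-\varsigma)\bigl(z'+(n-2)z\bigr)=0,\qquad \varsigma'=2\varsigma .
\]
The equilibrium $(z,z',\varsigma)=(2n,0,0)$ has the eigenvalue $2$ and two eigenvalues with negative real part.
Its unstable manifold yields a steady state $\ub_*$ with $r^2\ub_*\to2n$ as $r\to0$.
This solution extends to $r=R$, because its density satisfies $u_*>0$ and $(\log u_*)_s\le\mu s^{1-\gamma}/n^2$.

The difference $\ub-\ub_*$ is negative near $r=0$ and constant in time at $r=R$.
By (Z), it has boundedly many sign changes for $t\ge T/2$.
But by a diagonal argument, rescalings of $\ub-\ub_*$ at suitable times converge to $U_\infty-2n/r^2$, which has infinitely many.
\end{proof}

\begin{lemma}\label{lm:typeI}
If $\ub\le C/\lambda$ and $a=0$, then $u\le C/\lambda$.
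\end{lemma}

\begin{proof}
Suppose not.
By (D) there are $t_j\nearrow T$ and $r_j\to0$ such that $f_j:=\|u(\cdot,t_j)\|_\infty=u(r_j,t_j)$ satisfies $\lambda_jf_j\to\infty$, and $u\le2f_j$ on $[t_j-1/f_j,t_j]$.
Put $\delta_j=f_j^{-1/2}$ and $s_j=r_j^n$.

\emph{Step 1: each peak is a thin shell.}
On the above time interval $|D^2v|\le Cf_j$.
So (H) applies at the scale $\delta_j$ in a frame that moves with $\nabla v$ through the peak.
It gives $u(\cdot,t_j)\ge f_j/2$ for $|r-r_j|\le c\delta_j$.
Comparing with $\ub\le C/\lambda$ shows that $r_j/\delta_j\ge c\lambda_jf_j\to\infty$.

Let $o_j=w(s_j,t_j)$, so that $o_j\le Cs_j/\lambda_j$, and let $\rho_j=c_1r_j^{n-1}f_j^{1/2}$.
If $c_1$ is small, then $\rho_j\le o_j/2$, and at time $t_j$ we have $P\ge\rho_j^2$ and $S\le2s_j$ for $|\omega-o_j|\le\rho_j$.

\emph{Step 2: the shell persists.}
On these levels, compare $P$ with
\[
\tfrac14\bigl(\rho_j^2-(\omega-o_j)^2\bigr)-C_2\,o_j^\gamma(\lambda_j^\kappa-\lambda^\kappa).
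\]
At a contact point, \eqref{Plow} gives $\dot P\ge P(u/2-Co_j/s)$.
If this is negative, then $P\le Cs^{\gamma-1}o_j$.
Since $s\ge c\,o_j\lambda$ and $\gamma<2$, we get
\[
\dot P\ge-Co_j^2s^{\gamma-2}\ge-Co_j^\gamma\lambda^{\kappa-1}.
\]
So there is no contact if $C_2$ is large.
Moreover $o_j^\gamma\lambda_j^\kappa\le Cs_j^\gamma/\lambda_j=o(\rho_j^2)$.
Hence, for large $j$,
\[
P(o_j,t)\ge c\,s_j^\gamma f_j\qquad\text{for all }t\in[t_j,T).
\]

\emph{Step 3: the shell stays close to the origin.}
For large $C_3$, the function
\[
(o_j+\rho_j)\Bigl(1-\bigl(2-\tfrac s{2s_j}\bigr)_+^2-C_3\frac{t-t_j}{r_j^2}\Bigr)
\]
is a subsolution for $\cL$ in $s>2s_j$, $t>t_j$, and it lies below $w$ on the parabolic boundary.
We have $\rho_j/o_j\ge c\lambda_j/(r_j\delta_j)$, which is much larger than $\lambda_j/r_j^2$.
Therefore $w(4s_j,t)\ge o_j$, that is, $S_j(t):=S(o_j,t)\le4s_j$ on $[t_j,T)$.
With Step~2, we find for large $j$ that
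\[
u(S_j,t)\ge cf_j,\qquad S_j\,u(S_j,t)\ge cs_jf_j\ge3o_j .
\]

\emph{Step 4: there are too many peaks.}
Since $a=0$, we have $\underline s_j:=\inf_{t\ge t_j}S_j(t)>0$.
Pass to a subsequence with $8s_{j+1}\le\underline s_j$ and $cf_{j+1}>2\Lambda/\underline s_j$.
For $t\ge t_{j+1}$, the mean of $u(\cdot,t)$ over $[S_{j+1},S_j]$ is at most $2o_j/S_j$.
This is smaller than the values of $u$ at both endpoints, so each such interval contains a local minimum.
The number of sign changes of $u_r$ is thus unbounded as $t\nearrow T$.

In the original variables, however, $u_r/r$ solves a linear equation as in (Z) in a ball of $\R^{n+2}$, with zero boundary values.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rates}]
The lower bound in (i) follows by comparison with $y'=y^2$.
The upper bound follows from Lemmas~\ref{lm:mean} and~\ref{lm:typeI}.

For (ii), Lemma~\ref{lm:mean} gives $|\nabla v|\le Cr/\lambda$.
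Near a point with $|x|=r\le R/2$, the drift is therefore bounded after parabolic rescaling by $\ell=c\min\{\sqrt\lambda,\lambda/r\}$.
The local maximum estimate \cite{LSU} and radial symmetry yield
\[
u(x,t)\le C\sup_{t-\ell^2\le\tau\le t}\ell^{-n}\int_{B_\ell(x)}u(\cdot,\tau)\le\frac C\lambda\Bigl(1+\frac r\ell\Bigr)\le C\Bigl(\frac1\lambda+\frac{r^2}{\lambda^2}\Bigr).
\]
Hence $u\le(C\delta^{2/n}+o(1))\lambda^{-\gamma}$ where $r^n\le\delta\lambda$.
Where $r^n\ge\delta\lambda$, formula \eqref{expansion} and boundedness away from the origin show that $u$ equals the sum of the shells up to $o(\lambda^{-\gamma})$.
Each $\lambda^\gamma h_i$ has a positive limit, so letting $\delta\to0$ proves (ii).
\end{proof}

\end{document}
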